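# Exotic $(3+1)$-dimensional GHMC anti de-Sitter spacetimes.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that a GHMC anti de-Sitter spacetime whose Cauchy hypersurface is a closed hyperbolic $3$-manifold need not be a deformation of the fuchsian one. Such spacetimes exist over a positive proportion of the Dehn fillings of the figure-eight knot complement, even though the flat spacetimes over these manifolds are rigid. We also determine exactly which closed, orientable $3$-manifolds without hyperbolic pieces are Cauchy hypersurfaces of anti de-Sitter spacetimes.

## 1 - Introduction.

**1.1 - Introduction.** Let $\mathbb R^{3,2}$ be $\mathbb R^5$ with a symmetric bilinear form $\langle\cdot,\cdot\rangle$ of signature $(3,2)$, and let
$$\mathrm{AdS}:=\{x\in\mathbb R^{3,2}\ |\ \langle x,x\rangle=-1\}.$$
A time orientation of this quadric is the same as a continuous orientation of the negative definite planes of $\mathbb R^{3,2}$. We denote by $G$ the index $2$ subgroup of $\mathrm O(3,2)$ which preserves it. An *anti de-Sitter spacetime* is a time-oriented lorentzian manifold locally isometric to $\mathrm{AdS}$. It is *GHMC* when it contains a closed spacelike hypersurface, called a *Cauchy hypersurface*, which every inextensible causal curve meets exactly once, and when it cannot be enlarged without losing this property.

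Our starting point is the paper [21], in which Smith foliates $(3+1)$-dimensional flat GHMC spacetimes by hypersurfaces of constant scalar curvature, a result since extended to all dimensions by Bayard & Seppi in [8]. His argument rests on two structural facts, due to Barbot [4] and Bonsante [10]. First, the Cauchy hypersurface $N$ of such a spacetime is geometric, being modelled on $\mathbb R^3$, $\mathbb H^2\times\mathbb R$ or $\mathbb H^3$. Second, in the hyperbolic case, the spacetimes are parametrised by the vector space $H^1(\pi_1N;\mathbb R^{3,1})$. Each of them is therefore joined by a path to an explicit *fuchsian* spacetime, and solutions can be carried along this path. By the work [18] of Mess, the same picture holds for $(2+1)$-dimensional anti de-Sitter spacetimes, whose moduli space over a hyperbolic surface is a product of two Teichmüller spaces.

Whether it holds for anti de-Sitter spacetimes of higher dimension is a basic problem of the theory, raised in [7], in Section 5 of [6] and in [5]. Barbot & Mérigot [7] and Barbot [5] show that, when $N$ is hyperbolic, the holonomies of GHMC spacetimes fill a union of connected components of the space of representations. This leaves the question of whether there is any component besides the fuchsian one. In dimensions $4+1$ and higher, Lee & Marquis [16] and Monclair, Schlenker & Tholozan [19] construct spacetimes whose Cauchy hypersurfaces are not hyperbolic manifolds, and [16] also finds Coxeter groups with disconnected moduli spaces. To our knowledge, the question for closed hyperbolic $3$-manifolds has remained open. We show here that both of the above facts fail in dimension $3+1$.

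Let $N$ be a closed, connected $3$-manifold. We call a homomorphism $\rho:\pi_1N\to G$ *spacelike* when there exists a $\rho$-equivariant spacelike immersion $\tilde N\to\mathrm{AdS}$. These are exactly the holonomies of GHMC anti de-Sitter spacetimes with Cauchy hypersurface $N$. Indeed, in one direction we restrict the developing map, and in the other we thicken the immersion and take the maximal extension (c.f. [1] and [18]). Let $\mathcal A(N)$ be the space of conjugacy classes of spacelike homomorphisms. When $N$ is hyperbolic, its holonomy in $\mathrm{Isom}(\mathbb H^3)\subseteq G$ defines the *fuchsian point* of $\mathcal A(N)$.

**Theorem 1.1.1**

*Let $N_{p/q}$ be the $p/q$ Dehn filling of the figure-eight knot complement. There exists a non-empty open interval $I$ such that, for all but finitely many $p/q\in I$, the manifold $N:=N_{p/q}$ is hyperbolic and*

*(1) $H^1(\pi_1N;\mathbb R^{3,1})=0$;*

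*(2) the fuchsian point is both open and closed in $\mathcal A(N)$; and*

*(3) $N$ is the Cauchy hypersurface of a GHMC anti de-Sitter spacetime whose holonomy acts irreducibly on $\mathbb R^{3,2}$.*

*In particular, $\mathcal A(N)$ is disconnected.*

**Remark:** The interval can be taken arbitrarily close to $2\sqrt3$. The result is a special case of Theorem 4.3.1, below, which concerns general one-cusped manifolds. By (1), the fuchsian flat spacetime over $N$ has no deformations, and by (2), no continuity argument starting from the fuchsian case reaches the spacetimes of (3).

The second result concerns topology. A graph manifold is *chargeless* when each of its Seifert pieces has vanishing Euler number relative to the fibres of its neighbours. It is *bipartite* when its pieces can be given two colours so that different colours meet along every cutting surface. Precise definitions are in Section 2.3.

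**Theorem 1.1.2**

*Let $N$ be a closed, connected, orientable $3$-manifold whose prime and geometric decompositions have no hyperbolic piece. Then $N$ is the Cauchy hypersurface of a GHMC anti de-Sitter spacetime if and only if it is modelled on $\mathbb H^2\times\mathbb R$ or is a chargeless, bipartite graph manifold.*

**Remark:** Non-geometric manifolds with hyperbolic pieces also occur, for example the double of the figure-eight knot complement (Theorem 4.1.3). We do not classify these, nor do we count the components of $\mathcal A(N)$.

**Remark:** The proof of Theorem 1.1.1 is a lorentzian variant of Thurston's hyperbolic Dehn filling [22]. Its closest precedents are in convex projective geometry. Ballas, Danciger & Lee [3] deform cusps in order to build structures on doubles, and Ballas, Danciger, Lee & Marquis have announced exotic structures on Dehn fillings, under the hypothesis that a certain slope varies along a deformation. We owe the general strategy to these works. Here the slope is shown to vary by an algebraicity argument which needs no computation. Rigidity statements of the type (1) go back to Kapovich [14], Scannell [20] and Francaviglia & Porti [12]; we prove the version that we need.

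Theorem 1.1.2 is proved in Section 2. Theorem 1.1.1 is proved in Sections 3 and 4, which are independent of Section 2.

## 2 - Manifolds without hyperbolic pieces.

**2.1 - Spacelike homomorphisms.** Let $N$ be closed, connected and orientable, let $\rho$ be spacelike, and let $D:\tilde N\to\mathrm{AdS}$ be an equivariant spacelike immersion, with induced distance $d$. The following lemma is well known (c.f. [18] and [11]).

**Lemma 2.1.1**

*$\tilde N$ is diffeomorphic to $\mathbb R^3$, and $-\langle D(x),D(y)\rangle\geq\cosh d(x,y)$ for all $x,y\in\tilde N$.*

**Proof:** An orthogonal splitting of $\mathbb R^{3,2}$ into a positive and a negative subspace identifies $\mathrm{AdS}$ with $\mathbb H^3\times S^1$, with metric $g_{\mathbb H^3}-\cosh^2(r)d\theta^2$, where $r$ is the distance to the origin of $\mathbb H^3$. The projection $\tilde N\to\mathbb H^3$ does not decrease lengths. Since $\tilde N$ is complete, it is a covering, and thus a diffeomorphism. The image of $D$ is therefore the graph of a function $\theta$ with $|d\theta|<1/\cosh r$.

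First choose the splitting so that $r=\theta=0$ at $D(x)$. For $y\neq x$, integration gives $|\theta|<\arccos(1/\cosh r)$ at $D(y)$, so that $-\langle D(x),D(y)\rangle=\cosh r\cos\theta>1$. The two points thus span a lorentzian plane, and there is another splitting for which $\theta=0$ at both. For this splitting, $-\langle D(x),D(y)\rangle$ is the hyperbolic cosine of the distance between their projections, and that distance is at least $d(x,y)$. $\square$

It follows that $N$ is irreducible and aspherical, that $\rho$ is faithful and discrete, and that the word length satisfies
$$|\gamma|\leq C(1+\log\|\rho(\gamma)\|).\tag{2.1}$$
Let $\mathcal C$ be the closed convex cone generated by $D(\tilde N)$. It is invariant under $\rho$, and $\langle\cdot,\cdot\rangle\leq0$ on $\mathcal C\times\mathcal C$. We suppose for the rest of Section 2 that $N$ is not hyperbolic. Then $D$ is not totally geodesic, so that $\mathcal C$ has non-empty interior. It also contains no line, since any such line would be orthogonal to $\mathcal C$.

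**Lemma 2.1.2**

*Let $\Lambda\cong\mathbb Z^k$, with $k\geq2$, be an undistorted subgroup of $\pi_1N$. Then $k=2$, and $\rho(\Lambda)$ is diagonalisable over $\mathbb R$, with eigenvalues of moduli $e^{\pm\ell_1},e^{\pm\ell_2},1$, where $\ell_1,\ell_2:\Lambda\to\mathbb R$ are linearly independent homomorphisms. The eigenlines of $\pm\ell_1$ and those of $\pm\ell_2$ span two orthogonal lorentzian planes.*

**Proof:** Triangularise $\rho(\Lambda)$ over $\mathbb C$. Since the representation is self-dual, the logarithms of the moduli of the diagonal entries have the form $\pm\ell_1,\pm\ell_2,0$. Applying (2.1) to large powers of each element, we see that $\max(|\ell_1|,|\ell_2|)$ dominates a norm on $\Lambda$, and thus on $\Lambda\otimes\mathbb R$. Hence $k=2$ and $\ell_1,\ell_2$ are independent. Some element then has five eigenvalues of distinct moduli, and these are real. Finally, two eigenlines are orthogonal unless the corresponding homomorphisms sum to zero. $\square$

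**2.2 - Geometric manifolds.** Here and in the sequel, we denote
$$(a\wedge b)(w):=\langle b,w\rangle a-\langle a,w\rangle b.$$

**Lemma 2.2.1**

*If $N$ is geometric and not hyperbolic, then $\mathcal A(N)$ is non-empty if and only if $N$ is modelled on $\mathbb H^2\times\mathbb R$.*

**Proof:** Write $\mathbb R^{3,2}=\mathbb R^{2,1}\oplus\mathbb R^{1,1}$. The map
$$\iota:\mathbb H^2\times\mathbb H^1\to\mathrm{AdS},\qquad\iota(y,z):=(y+z)/\sqrt2,$$
is a spacelike immersion, equivariant under $\mathrm{Isom}(\mathbb H^2)\times\mathrm{Isom}(\mathbb H^1)\subseteq G$. This proves existence. For the converse, we are free to pass to finite covers. Asphericity excludes $S^3$ and $S^2\times\mathbb R$, and Lemma 2.1.2 excludes $\mathbb R^3$.

For $\mathrm{Nil}$ and $\widetilde{\mathrm{SL}}_2$, we may suppose that $N$ is an oriented circle bundle with non-zero Euler number. Its fibre $h$ is central and has finite order in homology. The generalised eigenspaces of $\rho(h)$ of maximal modulus sum to a $\pi_1N$-invariant subspace, and $\log|\det|$ on this subspace must vanish on $h$. The spectral radius of $\rho(h)$ is therefore $1$, and (2.1) gives $|h^j|=O(\log j)$. This is absurd, since $|h^j|$ grows at least like $\sqrt j$ in both geometries.

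For $\mathrm{Sol}$, we may suppose that $\pi_1N=\mathbb Z^2\rtimes\langle a\rangle$, where $a$ acts with eigenvalues $e^{\pm b}$ for some $b>0$. By the Lie-Kolchin theorem, we may also suppose that $\rho(\mathbb Z^2)$ is unipotent. Its elements then have the form $\exp(sY_++s'Y_-)$, where $(s,s')$ are coordinates in an eigenbasis of $a$, and $Y_\pm$ are commuting nilpotent matrices with $\mathrm{Ad}(\rho(a))Y_\pm=e^{\pm b}Y_\pm$. Both are non-zero, by discreteness.

Let $j$ be maximal such that $Y_+^j\neq0$. There are lattice points with $s'\to0$ and $s\to\pm\infty$, so that $(\pm1)^jY_+^j$ maps $\mathcal C$ into itself. Thus $j$ is even. The non-zero nilpotent elements of $\mathfrak{so}(3,2)$ have Jordan type $(5)$, $(3,1,1)$ or $(2,2,1)$, and the last is now excluded. Hence $Y_+^j$ has rank $1$, and is a multiple of $\langle\xi_+,\cdot\rangle\xi_+$ for some isotropic vector $\xi_+$. This vector is annihilated by $Y_\pm$ and expanded by $\rho(a)$. In the same way, $Y_-$ yields an isotropic vector $\xi_-$ which is annihilated by $Y_\pm$ and contracted by $\rho(a)$.

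Since $\xi_+$ and $\xi_-$ are independent, both matrices have type $(3,1,1)$. Thus $Y_\pm=y_\pm\wedge\xi_\pm$, where $y_\pm$ is not isotropic. The plane $W$ spanned by $\xi_\pm$ is then isotropic and $y_\pm\in W^\perp\setminus W$, so that $\langle y_+,y_-\rangle\neq0$. Consequently $Y_+Y_-$ has image $\mathbb R\xi_+$ whilst $Y_-Y_+$ has image $\mathbb R\xi_-$, which is absurd. $\square$

**2.3 - Graph manifolds.** By geometrisation (c.f. [2]), an irreducible, non-geometric $N$ without hyperbolic pieces is a *graph manifold*. That is, a canonical, non-empty family of tori and Klein bottles cuts it into Seifert pieces with hyperbolic base orbifolds. The lifts of these surfaces, called *walls*, cut $\tilde N$ into *blocks*, which form the vertices of a tree.

Let $\Gamma_v$ be the stabiliser of the block $v$, let $h_v\in\Gamma_v$ be a regular fibre, and let $Z_v$ be its centraliser in $\Gamma_v$. The group $Z_v$ has index at most $2$ in $\Gamma_v$ and contains a non-abelian free group. If $v$ and $w$ are adjacent, then $h_v$ and $h_w$ generate a copy of $\mathbb Z^2$ of finite index in the stabiliser of their common wall. This subgroup is undistorted in $\pi_1N$, by [15].

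We say that $N$ is *chargeless* (c.f. [13]) when, for all $v$, there is a homomorphism $\phi_v:Z_v\to\mathbb R$ such that $\phi_v(h_v)=1$ and $\phi_v(h_w)=0$ for all $w$ adjacent to $v$. We say that $N$ is *bipartite* when $\pi_1N$ preserves each colour of the $2$-colouring of the tree. In this case, no cutting surface is a Klein bottle.

**Lemma 2.3.1**

*If $N$ is a graph manifold and $\mathcal A(N)$ is non-empty, then $N$ is chargeless and bipartite.*

**Proof:** By Lemma 2.1.2, $k_v:=\rho(h_v^2)$ is diagonalisable with positive eigenvalues. Since its centraliser is not abelian, these eigenvalues are either $(e^a,1,1,1,e^{-a})$ or $(e^a,e^a,1,e^{-a},e^{-a})$ for some $a>0$.

In the second case, let $W$ be the top eigenspace. The projection $\lim e^{-ja}k_v^j$ onto $W$ maps $\mathcal C$ into itself. Thus $\mathcal C\cap W$ is a planar cone which has non-empty interior, contains no line and is invariant under $Z_v$. A finite index subgroup of $Z_v$ preserves both of its edges. This subgroup acts diagonally on $W$, on the bottom eigenspace, which is dual to $W$, and on the remaining line. It is therefore abelian, which is absurd.

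The first case thus holds for all $v$. Let $L_v$ be the lorentzian plane spanned by the attracting and repelling lines of $k_v$. If $w$ is adjacent to $v$ then, in the notation of Lemma 2.1.2, one of $h_v,h_w$ lies in the kernel of $\ell_1$ and the other lies in that of $\ell_2$. Hence $L_v\perp L_w$, and $k_w$ acts trivially on $L_v$. The logarithm of the modulus of the eigenvalue of $Z_v$ on the attracting line of $k_v$ is now, after rescaling, the desired homomorphism $\phi_v$.

Next, the projections $\lim e^{-ja}k_v^{\pm j}$ show that $\mathcal C$ contains a ray in each isotropic line of $L_v$. It therefore contains a timelike vector $a_v\in L_v$. For adjacent $v$ and $w$, let $\epsilon(v,w)=\pm1$ be the orientation of the basis $(a_v,a_w)$ of the negative definite plane that these vectors span. Since $\langle\cdot,\cdot\rangle\leq0$ on $\mathcal C\times\mathcal C$, the timelike vectors of $\mathcal C\cap L_v$ lie in a single time cone of $L_v$, and those of $\mathcal C\cap L_v^\perp$ lie in a single time cone of $L_v^\perp$. Thus $\epsilon(v,w)$ depends only on $v$. It is invariant under $\pi_1N$ and antisymmetric in $(v,w)$, so that $N$ is bipartite. $\square$

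**Lemma 2.3.2**

*If $N$ is a chargeless, bipartite graph manifold, then $\mathcal A(N)$ is non-empty.*

**Proof:** We first construct a metric of the type carried by the flip manifolds of [15]. Each $\Gamma_v$ acts isometrically on $\mathbb R$ in such a way that $h_v$ is a unit translation and the adjacent fibres act trivially. Indeed, if $Z_v=\Gamma_v$, we use $\phi_v$. Otherwise, we choose $s\in\Gamma_v\setminus Z_v$, replace $\phi_v(\gamma)$ by $\frac12(\phi_v(\gamma)-\phi_v(s\gamma s^{-1}))$, and let $s$ act by a reflection.

Give the base orbifold of each piece a hyperbolic metric with geodesic boundary, choosing the boundary lengths so that every adjacent fibre has translation length $1$. The product of the two actions gives the piece an $\mathbb H^2\times\mathbb R$ structure with totally geodesic boundary. On each cutting torus, the two fibres are orthonormal for both of the induced flat metrics, so that the gluing map is isotopic to an isometry. Each block is now the product of a convex subset of $\mathbb H^2$ with $\mathbb H^1$, and the two factors are exchanged across every wall.

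Call a map from a block into $\mathrm{AdS}$ *standard* when it has the form $g\circ\iota\circ j$, where $j$ is an isometric embedding into $\mathbb H^2\times\mathbb H^1$ and $g\in\mathrm O(3,2)$. The coset $gG$ depends only on the map. Near a wall, use coordinates $(a,s,b)$, where $(a,b)\in\mathbb H^1\times\mathbb H^1$ and $s$ is the signed distance to the wall. Writing $\mathbb R^{3,2}=\mathbb R^{1,1}\oplus\mathbb R\oplus\mathbb R^{1,1}$, consider the map
$$(a,s,b)\mapsto\frac1{\sqrt2}\begin{cases}(\cosh(s)a,\ \sinh(s),\ b)&\text{if }s\geq0,\\ (a,\ \sinh(s),\ \cosh(s)b)&\text{if }s\leq0.\end{cases}$$
This is a $C^1$ spacelike immersion which is standard on each side. The two sides differ by the isometry $(a,s,b)\mapsto(b,-s,a)$, which does not lie in $G$. Every standard map thus has a standard $C^1$ continuation across each wall. This continuation is unique, since the image of the wall and the transverse derivative together span $\mathbb R^{3,2}$.

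Since the blocks form a tree, we obtain a $C^1$ spacelike immersion of $\tilde N$, standard on each block, and unique up to a unique element of $\mathrm O(3,2)$. It is therefore equivariant under some homomorphism $\rho$. The coset $gG$ changes across every wall, so that $\rho$ takes values in $G$ when $N$ is bipartite. Finally, the immersion is a section of a flat bundle over the compact manifold $N$, and any smooth section which is $C^1$-close to it is also a spacelike immersion. $\square$

Theorem 1.1.2 now follows from Lemmas 2.1.1, 2.2.1, 2.3.1 and 2.3.2.

## 3 - Deformations of cusped manifolds.

**3.1 - Principal directions.** Fix an orthogonal decomposition
$$\mathbb R^{3,2}=E\oplus\mathrm{Span}(n,n')\oplus\mathbb Re_0,$$
where $E$ is a euclidean plane, identified with $\mathbb C$, the vectors $n,n'$ are isotropic, $\langle n,n'\rangle=1$ and $\langle e_0,e_0\rangle=-1$. Let $V:=e_0^\perp\cong\mathbb R^{3,1}$, and let $\sigma$ be the reflection in $V$. Under conjugation by $\sigma$, the Lie algebra of $G$ splits as $\mathfrak g=\mathfrak h\oplus V$. Here $\mathfrak h=\mathfrak{so}(V)$ is the $(+1)$-eigenspace, and the $(-1)$-eigenspace is identified with $V$ by $Y\mapsto Ye_0$.

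For $x\in E$, let $T(x):=\exp(x\wedge n)$. It fixes $n$ and $e_0$, and, for $y\in E$,
$$T(x)y=y-\langle x,y\rangle n,\qquad T(x)n'=n'+x-\tfrac12|x|^2n.$$
Let $\mathbb H^3$ be the component of $\mathrm{AdS}\cap V$ which contains the geodesic
$$\nu(r):=rn'-\frac n{2r},\qquad r>0.$$
The map $(x,r)\mapsto T(x)\nu(r)$ defines horospherical coordinates on $\mathbb H^3$.

From now on, $M$ is an orientable, one-cusped hyperbolic $3$-manifold of finite volume, truncated along a horospherical torus. We denote $\Gamma:=\pi_1M$ and $\Pi:=\pi_1\partial M$, and we fix a basis $(\mu,\lambda)$ of $\Pi$. We normalise the holonomy $\rho_0:\Gamma\to\mathrm{SO}_0(V)$ so that $\rho_0|_\Pi=T\circ A_0$ for some linear isomorphism $A_0:\Pi\otimes\mathbb R\to E$, so that $\{r\leq2\}$ covers an embedded cusp, and so that $\{r=1\}$ covers $\partial M$.

For every symmetric endomorphism $Q$ of $E$, we readily verify that
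$$\tau_Q(\gamma):=-Qx+\tfrac12\langle Qx,x\rangle n,\qquad x:=A_0\gamma,$$
is a $V$-valued cocycle on $\Pi$.

**Lemma 3.1.1**

*The map $Q\mapsto\tau_Q$ induces an isomorphism $\mathrm{Sym}(E)/\mathbb R\,\mathrm{Id}\to H^1(\Pi;V)$. Every cocycle takes values in $n^\perp$ and has $E$-component $-QA_0\gamma$, where $Q$ is symmetric and represents its class.*

**Proof:** The coboundary of $v\in V$ takes values in $n^\perp$ and has $E$-component $\langle v,n\rangle x$, and that of $-n'$ is $\tau_{\mathrm{Id}}$. The map is therefore well defined and injective. Since $H^0(\Pi;V)=\mathbb Rn$, Poincaré duality and the vanishing of the Euler characteristic give $\dim H^1(\Pi;V)=2$. Both assertions follow. $\square$

By Poincaré duality, the image of $H^1(\Gamma;V)$ in $H^1(\Pi;V)$ has half the dimension of the latter. It is thus spanned by the class of some non-zero, trace-free, symmetric $Q_0$. We call the two eigenlines of $Q_0$, and also their preimages under $A_0$, the *principal directions* of $M$. Such a direction is *irrational* when it contains no non-zero element of $\Pi$. We will work under the hypothesis
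$$\dim H^1(\Gamma;V)=1,\tag{3.1}$$
which says that restriction to $\Pi$ is injective.

**Lemma 3.1.2**

*The figure-eight knot complement satisfies (3.1). If $\mu$ and $\lambda$ are its meridian and longitude, then its principal directions are spanned by $\pm2\sqrt3\mu+\lambda$.*

**Proof:** We use three classical facts (c.f. [22]): $\Gamma$ is generated by two conjugates $a,b$ of $\mu$; the knot is amphichiral; and $A_0\lambda=\pm2\sqrt3\,iA_0\mu$.

We first argue as in [14] and [20]. If a cocycle $\tau$ restricts to a coboundary on $\langle\mu\rangle$, then $\tau(a)\in(a-1)V$ and $\tau(b)\in(b-1)V$. These two spaces are $2$-dimensional. Such cocycles thus form a space of dimension at most $4$, which contains the $4$-dimensional space of coboundaries. Restriction to $\langle\mu\rangle$ is therefore injective in cohomology, and (3.1) follows. Furthermore, $A_0\mu$ is not an eigenvector of $Q_0$. Indeed, otherwise the class of $Q_0$ would have a representative $Q$ with $QA_0\mu=0$, and $\tau_Q$ would vanish on $\mu$.

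By amphichirality and Mostow rigidity, some element of $\mathrm O(V)$ normalises $\rho_0(\Gamma)$, fixes $n$, and acts on $E=n^\perp/\mathbb Rn$ by a reflection $S$ which preserves the line of $A_0\mu$. It preserves the image of $H^1(\Gamma;V)$, so that $SQ_0S=\pm Q_0$. The sign is negative, since $A_0\mu$ is not an eigenvector of $Q_0$. The eigenlines of $Q_0$ thus make angles of $\pm\pi/4$ with $A_0\mu$, as desired. $\square$

**3.2 - Deforming the cusp group.** We henceforth assume (3.1). Let $u_0\in E$ be a unit vector in a principal direction. For small real numbers $c$, $t$ and $\theta$, denote
$$u:=e^{i\theta}u_0,\qquad f_1:=n+cn',\qquad f_2:=n-cn'+te_0,$$
$$Y_1:=u\wedge f_1,\qquad Y_2:=iu\wedge f_2.$$
The vectors $u,iu,f_1,f_2$ are mutually orthogonal, so that
$$Y_1Y_2=Y_2Y_1=0,\qquad Y_1^3=-2cY_1,\qquad Y_2^3=(2c+t^2)Y_2.\tag{3.2}$$
For $x=x_1u+x_2iu\in E$, denote $Y(x):=x_1Y_1+x_2Y_2$ and $P(x):=\exp Y(x)$. Then $P:E\to G$ is a homomorphism which coincides with $T$, for all $\theta$, when $c=t=0$. When $c>0$, $Y_1$ generates a rotation of period $2\pi/\sqrt{2c}$ and $Y_2$ generates a boost.

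We will need the dependence on the parameters to be algebraic, and we therefore use the Cayley transform $\mathrm{Cay}(Y):=(1+Y/2)(1-Y/2)^{-1}$. For small $z\in E$, denote $p:=(z,c,t,\theta)$, and define the homomorphism $\beta_p:\Pi\to G$ by
$$\beta_p(\mu):=\mathrm{Cay}(Y(A_0\mu)),\qquad\beta_p(\lambda):=\mathrm{Cay}(Y(A_0\lambda+z)).$$
This is rational in $(z,c,t,\tan(\theta/2))$, and conjugation by $\sigma$ replaces $t$ by $-t$. Since $\mathrm{Cay}(Y)=\exp(Y+Y^3/12+\cdots)$, it follows from (3.2) that
$$\beta_p=P\circ A_p,\tag{3.3}$$
where the linear isomorphism $A_p:\Pi\otimes\mathbb R\to E$ is analytic in $p$ and satisfies
$$A_p\mu=A_0\mu+O(|c|+t^2),\qquad A_p\lambda=A_0\lambda+z+O(|c|+t^2).$$

At each point $(0,0,0,\theta)$, we have $\beta_p=\rho_0|_\Pi$, and the derivatives of $\beta_p$ are $\mathfrak g$-valued cocycles. The derivative in the direction $\dot z$ is the $\mathfrak h$-valued cocycle
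$$\mu\mapsto0,\qquad\lambda\mapsto\dot z\wedge n.\tag{3.4}$$
The derivative in $t$ is $V$-valued. Since, for $c=0$,
$$P(x)e_0=e_0+t\left(-x_2iu+\tfrac12x_2^2n\right)+O(t^2),$$
this derivative is $\tau_{Q(\theta)}$, where $Q(\theta)$ is the orthogonal projection of $E$ onto $\mathbb Riu$.

**3.3 - Extension over the manifold.** Recall that a *Nash* function is one which is both real analytic and algebraic, and that the implicit function theorem holds in this class (c.f. [9]). We use $\tan(\theta/2)$ in place of $\theta$ whenever algebraicity is concerned. Let
$$\partial:H^1(\partial M;\mathfrak g)\to H^2(M,\partial M;\mathfrak g)$$
be the connecting homomorphism, where the coefficients are twisted by $\rho_0$. The following lemma is a finite-dimensional form of Kuranishi's method.

**Lemma 3.3.1**

*There exists a Nash map $K=(K_{\mathfrak h},K_V)$, from a neighbourhood of $p=0$ into $H^2(M,\partial M;\mathfrak h)\oplus H^2(M,\partial M;V)$, such that*

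*(1) if $K(p)=0$, then $\beta_p$ extends to a homomorphism $\rho_p:\Gamma\to G$. Each $\rho_p(\gamma)$ is the restriction of a Nash function of $p$ which equals $\rho_0(\gamma)$ at $(0,0,0,\theta)$;*

*(2) $K_{\mathfrak h}$ is even in $t$, $K_V$ is odd in $t$, and $\rho_p$ commutes with $\sigma$ when $t=0$; and*

*(3) $K$ vanishes at $(0,0,0,\theta)$, and its derivative at this point is the image under $\partial$ of the class of the derivative of $\beta_p$.*

**Proof:** Triangulate $M$ and order its vertices. A *connection* assigns elements $g_{ij}=g_{ji}^{-1}$ of $G$ to the oriented edges. It is *flat* when $R_{ijk}:=g_{ij}g_{jk}g_{ki}$ is trivial on every triangle. Represent $\rho_0$ by a flat $\mathrm{SO}_0(V)$-connection $g^0$ which is trivial on a maximal tree of $\partial M$. On the boundary edges, $g^0_{ij}=\rho_0(\gamma_{ij})$ for some $\gamma_{ij}\in\Pi$.

Let $(C^*,\delta)$ be the complex of $\mathfrak g$-valued simplicial cochains, twisted by $g^0$, which vanish on $\partial M$. For small $\xi\in C^1$, define a connection $g$ by $g_{ij}:=\beta_p(\gamma_{ij})$ on the boundary edges and by $g_{ij}:=\mathrm{Cay}(\xi_{ij})g^0_{ij}$ on all other edges $i<j$. It is flat over $\partial M$, so that
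$$F(\xi,p)_{ijk}:=\mathrm{Cay}^{-1}(R_{ijk}),\qquad i<j<k,$$
defines a rational map into $C^2$. At $\xi=0$ and $p=(0,0,0,\theta)$, this map vanishes and has derivative $\delta(\dot\xi+\eta)$, where $\eta$ is the boundary cocycle tangent to $\beta_p$, extended by zero.

Write $C^2=B\oplus H\oplus B'$, where $B$ is the space of coboundaries and $B\oplus H$ is that of cocycles. On every tetrahedron, we have the Bianchi identity
$$R_{ijk}R_{ikl}=(g_{ij}R_{jkl}g_{ji})R_{ijl},$$
which gives $\|\delta F\|\leq C\|g-g^0\|\,\|F\|$. Since $\delta$ is injective on $B'$, it follows that, for $g$ close to $g^0$, $F$ vanishes as soon as its components in $B$ and $H$ do.

Let $C'$ be a complement of the cocycles in $C^1$. Since $\delta:C'\to B$ is an isomorphism, there is a unique small $\xi(p)\in C'$, Nash in $p$, for which the $B$-component of $F$ vanishes. Let $K(p)$ be the $H$-component of $F(\xi(p),p)$. When it vanishes, let $\rho_p$ be the holonomy of $g$, based at a boundary vertex. Assertions (1) and (3) follow. Finally, if all complements are chosen to be invariant under $\sigma$, then the whole construction is equivariant, and (2) follows. $\square$

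**Theorem 3.3.2**

*There exist two Nash families $\rho^F_{c,\theta}$ and $\rho^E_{c,t}$ of homomorphisms $\Gamma\to G$, each defined near the origin of $\mathbb R^2$ and equal to $\rho_0$ there, such that*

*(1) $\rho^F_{c,\theta}$ takes values in $\mathrm{SO}_0(V)$ and extends $\beta_{(z,c,0,\theta)}$, where $z$ is a Nash function of $(c,\theta)$. When $c=0$, we have $z=0$ and $\rho^F_{0,\theta}=\rho_0$; and*

*(2) $\rho^E_{c,t}$ extends $\beta_{(z,c,t,\theta)}$, where $z$ and $\theta$ are Nash functions of $(c,t)$ which vanish at the origin.*

**Proof:** We use the classical infinitesimal rigidity of $M$ relative to its cusp: $H^1(\Gamma;\mathfrak h)$ has real dimension $2$, and restricts injectively into $H^1(\langle\mu\rangle;\mathfrak h)$ (c.f. [17]). By duality, $H^2(M,\partial M;\mathfrak h)$ also has dimension $2$.

For $\dot z\neq0$, the cocycle (3.4) is not a coboundary, because every element of $\mathfrak h$ which is fixed by $\mu$ is fixed by all of $\Pi$. Since it vanishes on $\mu$, its class does not extend to $\Gamma$, and thus has non-zero image under $\partial$. Hence $\partial_zK_{\mathfrak h}$ is invertible. The equation $K_{\mathfrak h}=0$ therefore has a unique small solution $z=z(c,t,\theta)$, which is even in $t$ and vanishes when $c=t=0$.

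After this substitution, $K_V$ remains odd in $t$, so that
$$K_V=t\,k(c,t,\theta)$$
for some Nash function $k$. Setting $t=0$ yields the first family.

By (3.1) and duality, $k$ takes values in a $1$-dimensional space, and $k(0,0,\theta)=\partial[\tau_{Q(\theta)}]$. The kernel of $\partial$ in $H^1(\Pi;V)$ consists of the classes of those matrices which are diagonal in the basis $(u_0,iu_0)$. The off-diagonal entry of $Q(\theta)$ in this basis is $-\frac12\sin2\theta$. Thus $k(0,0,\theta)$ is a non-zero multiple of $\sin2\theta$, and the equation $k=0$ can be solved for $\theta$. This yields the second family. $\square$

**3.4 - The slope.** For each member of either family, let $A$ be the isomorphism given by (3.3), and denote
$$v:=A^{-1}u\in\Pi\otimes\mathbb R.$$
We measure lengths and angles in $\Pi\otimes\mathbb R$ by means of $A_0$, the argument of $A_0^{-1}u_0$ being zero. For $\rho^F_{0,\theta}$, we have $\arg v=\theta$. The key point is that $\arg v$ also varies along the second family.

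**Lemma 3.4.1**

*If the direction of $u_0$ is irrational, then $\arg v$ is not constant along the curve $t\mapsto\rho^E_{0,t}$.*

**Proof:** Suppose the contrary. The linear forms $b_t(\gamma):=\langle A\gamma,iu\rangle$ then all have the same irrational kernel. Hence $b_t(\mu)\neq0$ and $b_t(\lambda)=s\,b_t(\mu)$ for some fixed irrational number $s$.

When $c=0$, $Y_1$ is nilpotent and the non-zero eigenvalues of $Y_2$ are $\pm t$. Thus $m(t):=e^{tb_t(\mu)}$ and $m(t)^s$ are eigenvalues of $\rho^E_{0,t}(\mu)$ and $\rho^E_{0,t}(\lambda)$ respectively. Both are therefore algebraic functions of $t$, and so they satisfy a non-trivial polynomial relation. Since $m$ is not constant, the functions $x^{j+sk}$, with $j,k\in\mathbb N$, are linearly dependent over some interval. This is absurd, since their exponents are distinct. $\square$

**Lemma 3.4.2**

*For all small $t\neq0$, $\rho^E_{0,t}$ acts irreducibly on $\mathbb R^{3,2}$.*

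**Proof:** The only proper, non-zero invariant subspaces of $\rho_0$ are $\mathbb Re_0$ and its orthogonal complement. By compactness of the grassmannians, every reducible homomorphism close to $\rho_0$ preserves a line close to $\mathbb Re_0$, and such a line is timelike.

Now choose $\gamma\in\Pi$ such that both coordinates of $A\gamma$ are non-zero. For $c=0$ and $t\neq0$, the vectors $u,iu,f_1,f_2$ are independent, and the fixed space of $P(A\gamma)$ is their orthogonal complement $\mathbb Rn$. Its other eigenvectors have eigenvalues different from $\pm1$, and are thus also isotropic. It therefore preserves no timelike line. $\square$

## 4 - Dehn fillings.

**4.1 - Closing the cusp.** We now construct the spacelike immersions. If $\zeta$ is any curve in $\mathrm{AdS}\cap E^\perp$, then $Y_1\zeta=\langle f_1,\zeta\rangle u$ and $Y_2\zeta=\langle f_2,\zeta\rangle iu$. The map $(x,r)\mapsto P(x)\zeta(r)$ therefore induces the metric
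$$\langle f_1,\zeta\rangle^2dx_1^2+\langle f_2,\zeta\rangle^2dx_2^2+\langle\zeta',\zeta'\rangle dr^2.\tag{4.1}$$
Let $D_0:\tilde M\to\mathbb H^3$ be the developing map. On the lift $U:=(\Pi\otimes\mathbb R)\times[1,2]$ of the collar of $\partial M$, it is given by $D_0(y,r)=T(A_0y)\nu(r)$.

**Lemma 4.1.1**

*Let $\rho:\Gamma\to G$ be sufficiently close to $\rho_0$. Let $D':U\to\mathrm{AdS}$ be smooth, $\rho|_\Pi$-equivariant, and sufficiently $C^1$-close to $D_0$ on a compact fundamental domain. Then there exists a $\rho$-equivariant spacelike immersion $D:\tilde M\to\mathrm{AdS}$ which equals $D'$ near $\{r=1\}\subseteq U$. If $\rho$ takes values in $\mathrm{SO}_0(V)$ and $D'$ takes values in $\mathbb H^3$, then so does $D$.*

**Proof:** Cover $M$ by the collar and finitely many balls which avoid a neighbourhood of $\partial M$. Restrict $D_0$ to one lift of each ball. These maps, together with $D'$, define local sections of the flat $\mathbb R^{3,2}$-bundle with holonomy $\rho$. Combine them by a fixed partition of unity. As $(\rho,D')$ tends to $(\rho_0,D_0)$, the resulting equivariant map tends to $D_0$ in the $C^1$ sense on a compact fundamental domain. It can thus be rescaled to take values in $\mathrm{AdS}$, and it is then a spacelike immersion. The last assertion holds since every step preserves $V$. $\square$

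For primitive $\alpha\in\Pi$, let $M_\alpha$ be the Dehn filling of $M$ with meridian $\alpha$.

**Lemma 4.1.2**

*Let $\rho$ be a member of either family with sufficiently small parameters. If $c>0$ and*
$$\alpha=\frac{2\pi}{\sqrt{2c}}\,v\tag{4.2}$$
*is a primitive element of $\Pi$, then $\rho$ descends to a spacelike homomorphism of $\pi_1M_\alpha$. If $\rho$ belongs to the first family, then this is the holonomy of a hyperbolic metric on $M_\alpha$.*

**Proof:** Since $A\alpha=(2\pi/\sqrt{2c})u$, we have $\rho(\alpha)=1$. Apply Lemma 4.1.1 to $D'(y,r):=P(Ay)\nu(r)$, and extend the resulting immersion by the same formula to $r_c<r\leq1$, where $r_c:=\sqrt{c/2}$. By (4.1), the induced metric on this region is
$$\left(r-\frac c{2r}\right)^2dx_1^2+\left(r+\frac c{2r}\right)^2dx_2^2+\frac{dr^2}{r^2}.$$

It remains to add the core. The matrix $Y_1$ generates the rotations about $\nu(r_c)$ of the hyperbolic plane $\mathbb H^3\cap\mathrm{Span}(u,n,n')$. Let $\Delta$ be the closed disk in this plane with centre $\nu(r_c)$ whose boundary passes through $\nu(1)$. By (4.2), the map
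$$(y,r)\mapsto(\exp(x_1Y_1)\nu(r),\,x_2),\qquad x:=Ay,$$
identifies $((\Pi\otimes\mathbb R)/\mathbb Z\alpha)\times\,]r_c,1]$ with the complement of the axis in $\Delta\times\mathbb R$. A generator of $\Pi/\mathbb Z\alpha$ acts on $\Delta\times\mathbb R$ by a rotation in the first factor and a non-trivial translation in the second. The quotient is a solid torus with meridian $\alpha$.

In these coordinates, the immersion is $(w,x_2)\mapsto\exp(x_2Y_2)w$, which is smooth and equivariant over the whole of $\Delta\times\mathbb R$. Its derivative in $x_2$ is the image under $\exp(x_2Y_2)$ of $Y_2w=(r+c/(2r))\,iu$. This vector is non-zero, spacelike and orthogonal to $\Delta$, so that the map is a spacelike immersion also along the axis. This proves the first assertion.

For the first family, the immersion takes values in $\mathbb H^3$, and is thus the developing map of a hyperbolic metric. $\square$

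Before continuing, we record what happens when $c$ is negative.

**Theorem 4.1.3**

*If $M$ satisfies (3.1), then its double is the Cauchy hypersurface of a GHMC anti de-Sitter spacetime.*

**Proof:** Consider $\rho:=\rho^E_{c,t}$, with $t\neq0$ small and $c=-t^2/4$. The vector $m:=n-cn'+(t/2)e_0$ is orthogonal to $u,iu,f_1,f_2$, and $\langle m,m\rangle=t^2/4$. The reflection $R$ in $m^\perp$ thus lies in $G$ and commutes with $P(E)$.

Let $\zeta$ be the geodesic through $\nu(1)$ in the plane spanned by $\nu(1)$ and $m$. As $t$ tends to $0$, it tends to $\nu$, so that Lemma 4.1.1 applies to $P(Ay)\zeta(r)$. In the direction of decreasing $r$, $\zeta$ meets $m^\perp$ orthogonally. Each $\langle f_j,\zeta\rangle$ is a non-zero multiple of the hyperbolic cosine of the distance to this point of intersection, so that (4.1) is positive definite all along $\zeta$. Since $R$ reverses $\zeta$, the immersion, continued as far as $m^\perp$, joins smoothly with its image under $R$. The homomorphism defined on the two halves of the double by $\rho$ and $R\rho R$ is therefore spacelike. $\square$

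**4.2 - Rigidity.** We now show that the fuchsian point is isolated when the filling slope stays away from the principal directions.

**Lemma 4.2.1**

*Suppose that $(c_k,\theta_k)$ tends to $(0,\theta_\infty)$ in the domain of the first family, where $c_k>0$ and $0<|\theta_\infty|<\pi/2$. For large $k$, $H^1(\Gamma;V)$ vanishes when $\Gamma$ acts through $\rho_k:=\rho^F_{c_k,\theta_k}$.*

**Proof:** Suppose the contrary. We identify cocycles with their values on a finite generating set, and fix a euclidean norm on the space of these values. Along a subsequence, there are unit cocycles $\tau_k$ for $\rho_k$ which are orthogonal to the coboundaries and which converge to a cocycle $\tau$ for $\rho_0$. Since $\rho_0$ fixes no non-zero vector of $V$, the spaces of coboundaries also converge, so that $\tau$ is not a coboundary. By (3.1) and Lemma 3.1.1, the $E$-component of $\tau|_\Pi$ is $-QA_0\gamma$, where $Q$ is not scalar and its eigenlines are the principal directions.

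Denote $u_k:=e^{i\theta_k}u_0$ and $u_\infty:=e^{i\theta_\infty}u_0$. Fix $\gamma_0\in\Pi$ such that $A_0\gamma_0$ is neither parallel nor orthogonal to $u_\infty$. For large $k$, $\rho_k(\gamma_0)$ acts on $V$ as the direct sum of a rotation through a small non-zero angle and a non-trivial boost. Thus $\rho_k(\gamma_0)-1$ is invertible and, since $\Pi$ is abelian, $\tau_k|_\Pi$ is the coboundary of some vector $w_k$. Denoting $\omega_k:=\sqrt{2c_k}$ and $x_1:=\langle A\gamma,u_k\rangle$, we obtain, for all $\gamma\in\Pi$,
$$\langle\tau_k(\gamma),u_k\rangle=\langle w_k,\exp(-x_1Y_1)u_k-u_k\rangle=a_k\frac{\sin\omega_kx_1}{\omega_k}+b_k\frac{1-\cos\omega_kx_1}{\omega_k^2},$$
where $a_k$ and $b_k$ do not depend on $\gamma$. Evaluating at $\gamma_0$ and at its square, we see that $a_k$ and $b_k$ converge to limits $a$ and $b$. Hence, for all $x\in A_0\Pi$,
$$-\langle Qx,u_\infty\rangle=a\langle x,u_\infty\rangle+\tfrac12b\langle x,u_\infty\rangle^2.$$
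It follows that $b=0$ and that $Qu_\infty=-au_\infty$. This is absurd, since $u_\infty$ is not principal. $\square$

**Lemma 4.2.2**

*If $N$ is a closed, orientable hyperbolic $3$-manifold with $H^1(\pi_1N;V)=0$, then the fuchsian point is open and closed in $\mathcal A(N)$.*

**Proof:** By Calabi-Weil rigidity, $H^1(\pi_1N;\mathfrak h)=0$, and so $H^1(\pi_1N;\mathfrak g)=0$. By Weil's theorem [23], the conjugacy class of the fuchsian homomorphism is therefore open in $\mathrm{Hom}(\pi_1N,G)$.

Any homomorphism $\rho$ in its closure has the same character, and so has composition factors $V$ and $\mathbb R$. Since $V$ is self-dual and $H^1(\pi_1N;V)=0$, every extension of one of these factors by the other splits. Thus $\rho$ is the direct sum of $V$ and $\mathbb R$, and the summands are orthogonal since they are not isomorphic. The invariant form on $V$ is unique up to scale, and the signature forces this scale to be positive and the fixed line to be timelike. Hence $\rho$ is conjugate to the fuchsian homomorphism in $\mathrm O(3,2)$. Composing with $\sigma$ if necessary, we see that it is also conjugate to it in $G$. $\square$

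**4.3 - Existence of exotic spacetimes.** It remains to show that the two families fill the same slopes.

**Theorem 4.3.1**

*Let $M$ be an orientable, one-cusped hyperbolic $3$-manifold of finite volume. Suppose that $\dim H^1(\pi_1M;\mathbb R^{3,1})=1$ and that $M$ has an irrational principal direction. Arbitrarily close to this direction, there exists a non-empty open cone in $\Pi\otimes\mathbb R$ such that, for all but finitely many primitive $\alpha\in\Pi$ in this cone,*

*(1) $M_\alpha$ is hyperbolic and $H^1(\pi_1M_\alpha;\mathbb R^{3,1})=0$;*

*(2) the fuchsian point is open and closed in $\mathcal A(M_\alpha)$; and*

*(3) there exists a spacelike homomorphism of $\pi_1M_\alpha$ which acts irreducibly on $\mathbb R^{3,2}$.*

**Proof:** Choose $u_0$ in the irrational direction, and restrict both families to neighbourhoods of the origin over which Lemma 4.1.2 applies. On the parameter space of each family, consider the analytic map
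$$\Psi:=\left(\frac c{2\pi^2|v|^2},\ \arg v\right).$$
The conditions $c>0$ and (4.2) together say that $\Psi=(|\alpha|^{-2},\arg\alpha)$. At a point where $c=0$, $\Psi$ is a local diffeomorphism whenever the derivative of $\arg v$ in the other parameter is non-zero.

For the first family, $\Psi(0,\theta)=(0,\theta)$. Hence $\Psi$ has a continuous local inverse over $]-\epsilon,\epsilon[^2$, for some $\epsilon\in\,]0,\pi/2[$, and this inverse fixes every point $(0,\theta)$.

For the second family, by Lemmas 3.4.1 and 3.4.2 and analyticity, there exists an arbitrarily small $t_*\neq0$ such that $\rho^E_{0,t_*}$ is irreducible and, at $(0,t_*)$,
$$\partial_t\arg v\neq0\qquad\text{and}\qquad0<|\arg v|<\epsilon.$$
Irreducibility is an open condition. There is thus a neighbourhood of $(0,t_*)$, consisting of irreducible homomorphisms, whose image under $\Psi$ contains $[0,\delta[\,\times J$. Here $0<\delta<\epsilon$, and $J$ is a compact interval with non-empty interior contained in $]-\epsilon,\epsilon[\,\setminus\{0\}$.

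Now let $\alpha\in\Pi$ be primitive with $\arg\alpha\in J$. With finitely many exceptions, $|\alpha|^{-2}<\delta$, so that each family has a member which satisfies (4.2). By Lemma 4.1.2, the member of the second family proves (3), and the member of the first is the holonomy of a hyperbolic metric on $M_\alpha$.

As $|\alpha|$ tends to infinity, the parameters of this hyperbolic holonomy accumulate only on $\{0\}\times J$. By Lemma 4.2.1, $H^1(\Gamma;V)$ therefore vanishes for all but finitely many $\alpha$. Since $\Gamma$ surjects onto $\pi_1M_\alpha$, the space $H^1(\pi_1M_\alpha;V)$ injects into $H^1(\Gamma;V)$, and (1) follows. Finally, (2) follows by Lemma 4.2.2. $\square$

By Lemma 3.1.2, the figure-eight knot complement satisfies these hypotheses, with principal slope $2\sqrt3$. This proves Theorem 1.1.1.

## 5 - Bibliography.

[1] Andersson L., Barbot T., Béguin F., Zeghib A., Cosmological time versus CMC time in spacetimes of constant curvature, *Asian J. Math.*, **16**, (2012), 37–88

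[2] Aschenbrenner M., Friedl S., Wilton H., *3-manifold groups*, European Mathematical Society, Zürich, (2015)

[3] Ballas S., Danciger J., Lee G.-S., Convex projective structures on nonhyperbolic three-manifolds, *Geom. Topol.*, **22**, (2018), 1593–1646

[4] Barbot T., Globally hyperbolic flat space-times, *J. Geom. Phys.*, **53**, (2005), 123–165

[5] Barbot T., Deformations of Fuchsian AdS representations are quasi-Fuchsian, *J. Differential Geom.*, **101**, (2015), 1–46

[6] Barbot T., Bonsante F., Danciger J., Goldman W. M., Guéritaud F., Kassel F., Krasnov K., Schlenker J.-M., Zeghib A., Some open questions on anti-de Sitter geometry, arXiv:1205.6103

[7] Barbot T., Mérigot Q., Anosov AdS representations are quasi-Fuchsian, *Groups Geom. Dyn.*, **6**, (2012), 441–483

[8] Bayard P., Seppi A., Entire hypersurfaces of constant scalar curvature in Minkowski space, arXiv:2408.10042

[9] Bochnak J., Coste M., Roy M.-F., *Real algebraic geometry*, Springer-Verlag, Berlin, (1998)

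[10] Bonsante F., Flat spacetimes with compact hyperbolic Cauchy surfaces, *J. Differential Geom.*, **69**, (2005), 441–521

[11] Collier B., Tholozan N., Toulisse J., The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$, *Duke Math. J.*, **168**, (2019), 2873–2949

[12] Francaviglia S., Porti J., Rigidity of representations in $\mathrm{SO}(4,1)$ for Dehn fillings on 2-bridge knots, *Pacific J. Math.*, **238**, (2008), 249–274

[13] Hagen M. F., Przytycki P., Cocompactly cubulated graph manifolds, *Israel J. Math.*, **207**, (2015), 377–394

[14] Kapovich M., Deformations of representations of discrete subgroups of $\mathrm{SO}(3,1)$, *Math. Ann.*, **299**, (1994), 341–354

[15] Kapovich M., Leeb B., 3-manifold groups and nonpositive curvature, *Geom. Funct. Anal.*, **8**, (1998), 841–852

[16] Lee G.-S., Marquis L., Anti-de Sitter strictly GHC-regular groups which are not lattices, *Trans. Amer. Math. Soc.*, **372**, (2019), 153–186

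[17] Menal-Ferrer P., Porti J., Twisted cohomology for hyperbolic three manifolds, *Osaka J. Math.*, **49**, (2012), 741–769

[18] Mess G., Lorentz spacetimes of constant curvature, *Geom. Dedicata*, **126**, (2007), 3–45

[19] Monclair D., Schlenker J.-M., Tholozan N., Gromov-Thurston manifolds and anti-de Sitter geometry, arXiv:2310.12003

[20] Scannell K. P., Local rigidity of hyperbolic 3-manifolds after Dehn surgery, *Duke Math. J.*, **114**, (2002), 1–14

[21] Smith G., Constant scalar curvature hypersurfaces in $(3+1)$-dimensional GHMC Minkowski spacetimes, arXiv:1703.08886

[22] Thurston W. P., *The geometry and topology of three-manifolds*, lecture notes, Princeton University, (1979)

[23] Weil A., Remarks on the cohomology of groups, *Ann. of Math.*, **80**, (1964), 149–157
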